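\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\title{A thick-thin dichotomy for the topological overlap of Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\newtheorem{guess}[proposition]{Guess}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SOL}{\textup{SOL}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\Aff}{\textup{Aff}}
\newcommand{\Cov}{\textup{Cov}}
\newcommand{\TO}{\textup{TO}}
\newcommand{\ad}{\textup{ad}}
\newcommand{\Ad}{\textup{Ad}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
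\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $q$, a connected Lie group is either topologically thick or topologically thin in the sense of Hume. The dimension at which the change occurs is determined by the weights of the adjoint representation of a triangulable model of the group. This extends the Hume--Mackay--Tessera dichotomy for separation profiles to all dimensions. We also show that a product of horocyclic products of trees is thick up to its top dimension. As applications, the rank of a connected Lie group or polycyclic group is monotone under regular maps, and Hume's obstruction to regular maps from horocyclic products extends to products of these spaces and to all connected Lie groups as targets.
\end{abstract}

\section{Introduction}

One way to obstruct coarse embeddings is to measure how well the finite subsets of a space expand. For graph expansion this is done by the separation profile of Benjamini--Schramm--Tim\'ar \cite{BST}. Hume--Mackay--Tessera showed that on a connected unimodular Lie group this profile is either of order $r/\ln r$ or at most $r^\theta$ with $\theta<1$, and that the Lie algebra decides which \cite[Theorem 1.5]{HMT}.

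Hume \cite{Hume} introduced profiles which play the same role for Gromov's topological expansion \cite{Gromov}. For a metric space $X$, the \textbf{topological overlap profile} $\TO^q_X(r)$ is the least $t$ with the following property: each subset covered by $r$ unit balls has a continuous map to $\R^q$ all of whose fibres can be covered by $t$ unit balls. Write $f\lesssim g$ when $f(r)\leq Cg(Cr)+C$ for some constant $C$, and $f\simeq g$ when also $g\lesssim f$. The space $X$ is \textbf{$q$-thick} if $\TO^q_X(r)\gtrsim r/\ln(1+r)^\beta$ for some $\beta$, and \textbf{$q$-thin} if $\TO^q_X(r)\lesssim r^\theta$ for some $\theta<1$.

Hume proved that the horocyclic product $H^{d+1}$ of $d+1$ trees is $d$-thick. With \cite{BN}, it follows that a symmetric space of non-compact type and rank $d$ is $(d-1)$-thick. He also proved that symmetric spaces are thin above their corank. These bounds and a product inequality rule out regular maps from $H^{d+1}$ into two families of targets \cite[Theorems 1.18, 1.19 and Corollary 1.15]{Hume}.

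In this paper we decide between thickness and thinness for every connected Lie group and every $q$. A Lie group $S$ is \textbf{triangulable} if it is connected, simply connected and solvable, and all the operators $\ad X$ have real eigenvalues. In a suitable basis these operators are triangular. Their diagonal entries are linear forms $\lambda_1,\ldots,\lambda_{\dim S}$ on the Lie algebra, called the \textbf{weights}.

\begin{definition}
The \textbf{rank} $\rho(S)$ is the dimension of the span of the weights. We call $S$ \textbf{balanced} if $\sum_i p_i\lambda_i=0$ for some strictly positive numbers $p_i$. Set
\[
\tau(S)=\begin{cases}\rho(S) & \text{if $S$ is balanced},\\ \rho(S)-1 & \text{otherwise.}\end{cases}
\]
\end{definition}

Every connected Lie group $G$, with a left-invariant Riemannian metric, is quasi-isometric to a triangulable group $S$, which can be constructed explicitly from $G$ (\cite{Cornulier}, \cite[Lemma 3.A.1]{CT}). We put $\rho(G)=\rho(S)$ and $\tau(G)=\tau(S)$. We will see that the choice of $S$ does not matter.

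\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group and let $q\geq1$.
\begin{enumerate}
\item[(i)] If $q\leq\tau(G)$, then $G$ is $q$-thick.
\item[(ii)] If $q>\tau(G)$, then $G$ is $q$-thin.
\end{enumerate}
\end{theorem}

For $q=1$, part (i) and the unimodular case of part (ii) follow from \cite[Theorems 1.5 and 1.9]{HMT}. Here are some values of $\tau$.
\begin{itemize}
\item A unimodular triangulable group is balanced, so $\tau=\rho$. For instance, $\SOL^k$ is $k$-thick and $(k+1)$-thin.
\item Suppose $\R^d$ acts diagonally on $\R^n$ with weights spanning $(\R^d)^*$. Then $\tau(\R^n\rtimes\R^d)$ is $d$ if $0$ is interior to the convex hull of these weights, and $d-1$ otherwise.
\item For a non-compact semisimple group with finite centre, $\rho$ is the real rank and $\tau=\rho-1$, in agreement with \cite[Guess 1.31]{Hume}.
\end{itemize}

\subsection{Horocyclic products}

Let $T$ be the $3$-regular tree. Give it a height function $h:T\to\R$, integral on vertices, such that each vertex has two neighbours above it and one below. Linear forms $\alpha_1,\ldots,\alpha_n$ on a vector space $A$ \textbf{positively span} $A^*$ if each non-zero $a\in A$ has $\alpha_i(a)>0$ for some $i$. Equivalently, they span $A^*$ and satisfy a linear relation with strictly positive coefficients. Define
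\[
T(\alpha)=\{(a,x_1,\ldots,x_n)\in A\times T^n : h(x_i)=\alpha_i(a)\text{ for all } i\},
\]
with the restriction of a product metric.

\begin{theorem}\label{thm:trees}
If non-zero forms $\alpha_1,\ldots,\alpha_n$ positively span $A^*$ and $\dim A=q\geq1$, then $T(\alpha)$ is $q$-thick.
\end{theorem}

Hume's space $H^{q+1}$ corresponds to $q+1$ forms with sum zero. The forms $\pm a_1,\ldots,\pm a_q$ give the product of $q$ copies of $H^2$, which is a Cayley graph of the lamplighter group $\Z_2\wr\Z$. This case cannot be deduced by multiplying together well-expanding subsets of the factors. Indeed, for a finite bounded degree graph $\Gamma$, project $\Gamma\times\Gamma$ to $\Gamma$ and draw $\Gamma$ in the plane. The fibres of this map have size only $O(|\Gamma|)$.

\subsection{Obstructions to regular maps}

Regular maps (see \S\ref{sec:prelim}) include coarse and quasi-isometric embeddings.

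\begin{theorem}\label{thm:obstruct}
Let $G$ and $G'$ be connected Lie groups.
\begin{enumerate}
\item[(i)] If there is a regular map $G\to G'$, then $\tau(G)\leq\tau(G')$ and $\rho(G)\leq\rho(G')$.
\item[(ii)] If $d_1,\ldots,d_k\geq1$ and there is a regular map from the vertex set of $H^{d_1+1}\times\cdots\times H^{d_k+1}$ to $G$, then $d_1+\cdots+d_k\leq\tau(G)$.
\end{enumerate}
\end{theorem}

The theorem also applies to polycyclic groups, since they are virtually uniform lattices in connected Lie groups. Each target in \cite[Theorem 1.19]{Hume} maps regularly to a Lie group with $\tau<d$, so that theorem is contained in the case $k=1$ of (ii). As a further example, neither $\SOL\times\SOL$ nor $(\Z_2\wr\Z)^2$ maps regularly to $\SL(3,\R)$, or to a triangulable group $N\rtimes\R$ with $N$ nilpotent.

Monotonicity of rank under coarse embeddings of symmetric spaces and Euclidean buildings, with no Euclidean factor in the domain, is due to Bensaid \cite{Bensaid}. Hagen--Sisto \cite{HS} obtain related obstructions for hierarchically hyperbolic targets.

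Theorem \ref{thm:main} also answers both parts of \cite[Question 1.27]{Hume} for Lie groups.

\begin{corollary}\label{cor:products}
Let $G,G'$ be connected Lie groups. If $G$ is $q$-thick and $G'$ is $q'$-thick, then $G\times G'$ is $(q+q')$-thick. The same holds with ``thin'' in place of ``thick''.
\end{corollary}

\subsection{The power of the logarithm}

Below the rank we can often give the exact order of the profile.

\begin{proposition}\label{prop:logs}
Every connected Lie group $G$ satisfies $\TO^q_G(r)\lesssim r/\ln(1+r)^q$ for all $q\geq1$. If $G$ is quasi-isometric to a triangulable group $N\rtimes\R^d$ with $N$ nilpotent, then $\TO^q_G(r)\simeq r/\ln(1+r)^q$ for $1\leq q<\rho(G)$.
\end{proposition}

\subsection{Questions and guesses}

We do not determine the best exponent $\theta$ in the thin range. We also do not determine the best exponent $\beta$ outside the cases of Proposition \ref{prop:logs}. The sets we use in $\SOL\times\SOL$ are unions of product sets of many different shapes. We expect, but have not proved, that this costs one extra logarithm.

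\begin{guess}
$\TO^2_{\SOL\times\SOL}(r)\simeq r/\ln(1+r)^3$.
\end{guess}

\begin{question}
Let $G=\R^n\rtimes\R^d$ be diagonal with $\tau(G)=d\geq1$. Let $\nu$ be the least size of a positively spanning set of weights. Is $\TO^d_G(r)\simeq r/\ln(1+r)^{\nu-1}$?
\end{question}

\subsection{Plan of the paper}

After fixing notation in \S\ref{sec:prelim}, we prove the upper bounds in \S\ref{sec:upper} by slicing the group into cosets of a $1$-thin subgroup. Most of the work lies in the lower bounds. In \S\ref{sec:criterion} we give a criterion for thickness, in which random chain maps take the place of Hume's coarse constructions. We apply it to products of trees in \S\ref{sec:trees}. In the rest of \S\ref{sec:lower} we reduce a general Lie group to commuting lines and Heisenberg groups, and apply the criterion there. The applications are deduced in \S\ref{sec:applications}.

\section{Profiles and triangulable groups}\label{sec:prelim}

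All ambient metric spaces below are proper and have bounded geometry. We write $\Cov(Z)$ for the least number of closed unit balls of the ambient space covering $Z$. We set
\[
\TO^q(Z)=\min_{f}\max_{y\in\R^q}\Cov(f^{-1}(y)),
\]
where $f$ runs over continuous maps $Z\to\R^q$. Then $\TO^q_X(r)$ is the maximum of $\TO^q(Z)$ over compact $Z\subseteq X$ with $\Cov(Z)\leq r$. It is non-increasing in $q$. Compactness and the Lebesgue number lemma give the following.

\begin{lemma}\label{lem:compact}
Let $Z$ be compact and let $f:Z\to\R^q$ be continuous, with every fibre covered by $t$ unit balls. Then the preimage of every set of sufficiently small diameter is covered by $t$ balls of radius $2$.
\end{lemma}

A map is \textbf{regular} if for each $R$ there is an $R'$ such that images of $R$-balls have diameter at most $R'$, and preimages of $R$-balls are covered by $R'$ unit balls. For bounded degree graphs this is the usual notion.

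\begin{lemma}\label{lem:mono}
If $G$ is a connected Lie group and $\varphi:X\to G$ is regular, then $\TO^q_X\lesssim\TO^q_G$ for all $q$.
\end{lemma}

\begin{proof}
For continuous $\varphi$ one precomposes maps to $\R^q$ with $\varphi$; see \cite[Proposition 3.12]{Hume}. So we only need a continuous map at bounded distance from $\varphi$.

Let $G_0$ be a maximal compact subgroup. The space $G/G_0$ is contractible and homogeneous, hence uniformly contractible. The projection $G\to G/G_0$ is a quasi-isometry and has a continuous section. Cover $X$ by the open $2$-balls about a maximal $1$-separated set, and map $X$ to the finite dimensional nerve by a partition of unity. Now $\varphi$ defines a map from the vertices of the nerve to $G/G_0$. Extend it over successive skeleta so that simplices have images of bounded diameter, and compose with the section.
\end{proof}

Let $S$ be triangulable with Lie algebra $\fs$. We use the following standard facts. The exponential map is a diffeomorphism, and $[\fs,\fs]$ is nilpotent. Connected Lie subgroups are closed and triangulable, and their inclusions are regular. A Cartan subalgebra $\fc$ is nilpotent and gives a decomposition into generalised eigenspaces
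\[
\fs=\bigoplus_{\alpha\in\fc^*}\fs_\alpha,\qquad \fs_0=\fc,\qquad [\fs_\alpha,\fs_{\alpha'}]\subseteq\fs_{\alpha+\alpha'}.
\]
Each non-zero $\fs_\alpha$ contains a common eigenvector of $\ad\,\fc$. For $\alpha\neq0$ we have $\fs_\alpha\subseteq[\fs,\fs]$. The weights vanish on $[\fs,\fs]$, so restriction to $\fc$ identifies them with the $\alpha$ which occur in the decomposition. We also need three elementary estimates.
\begin{enumerate}
\item[(E1)] A ball of radius $R\geq1$ in $S$ is covered by $\exp(O(R))$ unit balls.
\item[(E2)] Suppose some operator $\ad\,v$ preserves a subspace of $\fs$ and has only positive eigenvalues there. Then $d(1,\exp X)=O(\ln(2+\|X\|))$ for $X$ in that subspace. (Conjugate by $\exp(-sv)$.)
\item[(E3)] Let $R\geq2$. The exponential map of a simply connected nilpotent group is $R^{O(1)}$-Lipschitz on the $R$-ball about $0$. A unipotent representation of the group has norm at most $R^{O(1)}$ on the $R$-ball about $1$.
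\end{enumerate}

\section{Upper bounds}\label{sec:upper}

Here we prove Theorem \ref{thm:main}(ii) for triangulable groups.

\subsection{Gluing real-valued functions}

\begin{lemma}\label{lem:glue}
Let $Z$ be compact and let $\pi:Z\to\R^k$ be continuous. For $m\in\Z^k$ put $Z_m=\pi^{-1}(m+[-1,1]^k)$. Then
\[
\TO^{k+1}(Z)\leq3^k\max_m\TO^1(Z_m).
\]
\end{lemma}

\begin{proof}
Choose optimal maps $f_m:Z_m\to[0,1]$ and define
\[
f(z)=\min\{f_m(z)+4\|\pi(z)-m\|_\infty : z\in Z_m\}.
\]
A nearest lattice point shows that $f\leq3$. So terms with $\|\pi(z)-m\|_\infty>3/4$ never attain the minimum, and $f$ is continuous. A fibre of $(\pi,f)$ meets at most $3^k$ of the sets $Z_m$. It is contained in the union of one fibre of $f_m$ for each such $m$.
\end{proof}

\subsection{The fibres}

Doubling spaces and hyperbolic spaces of bounded geometry are $1$-thin; see \cite[\S1.4]{Hume}. We need the following extension.

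\begin{lemma}\label{lem:fibre}
Let $K$ be a triangulable group whose weights are non-negative multiples of a single linear form. Then $K$ is $1$-thin.
\end{lemma}

\begin{proof}
If all weights vanish, then $K$ is nilpotent and hence doubling. Otherwise $K=E\rtimes C$, where $C=\exp\fc$ and the Lie algebra $\fe$ of $E$ is the sum of the generalised eigenspaces with non-zero weight. These weights have the form $\mu t$, where $\mu>0$ and $t:C\to\R$ is a homomorphism.

Let $\delta_s$ be the automorphism of $\fe$ which multiplies the $\mu t$-space by $e^{\mu s}$. Then $\Ad(c)|_{\fe}=\delta_{t(c)}U(c)$, where $U$ is a unipotent representation of $C$ commuting with $\delta$. The group $H=E\rtimes_\delta\R$ is hyperbolic \cite{Heintze}, so $\TO^1_H(r)\lesssim r^\theta$ for some $\theta\in(0,1)$.

Define $\psi:K\to H$ by $\psi(nc)=(n,t(c))$. For $g=nc$ and $g'=n'c'$, put $\xi=\delta_{-t(c)}\log(n^{-1}n')$. Then
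\begin{equation}\label{eq:compare}
g^{-1}g'=\exp(U(c)^{-1}\xi)\,c^{-1}c',\qquad \psi(g)^{-1}\psi(g')=(\exp\xi,\,t(c^{-1}c')).
\end{equation}

Let $\Gamma$ be the $1$-skeleton of a nerve of $K$ as in Lemma \ref{lem:mono}. Let $F$ be a subgraph with $r$ vertices, and let $R\geq2$. We will delete few vertices of $F$ so that every remaining component has at most $r/2$ vertices.

\textbf{Step 1: localising in $C$.} Adjacent vertices project to points of $C$ at distance at most some constant $D$. Fix a maximal $R$-separated subset of $C$. Given $s\in[R,2R]$, delete each vertex whose projection has distance in $[s,s+D]$ from some point of this subset. As $C$ is doubling, a given vertex is deleted for a set of $s$ of measure $O(1)$. So for some $s$ only $O(r/R)$ vertices are deleted.

Each remaining component projects into a ball of radius $2R$. At most one component $F'$ has more than $r/2$ vertices. If there is one, translate it so that this ball is centred at $1$.

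\textbf{Step 2: cutting in $H$.} On $F'$ we have $\|U(c)^{\pm1}\|\leq R^{O(1)}$ by (E3). By \eqref{eq:compare} and (E2), adjacent vertices of $F'$ have $\psi$-images at distance $O(\ln R)$. For the same reason, if $d(\psi(g),\psi(g'))\leq2$ and $d(c,c')\leq2$, then $d(g,g')=O(\ln R)$. The projection of $F'$ to $C$ is covered by $R^{O(1)}$ unit balls. So by (E1), a unit ball of $H$ contains the images of at most $R^{O(1)}$ vertices.

Map the edges of $F'$ to geodesics in $H$. By (E1), the image is covered by $R^{O(1)}r$ unit balls, and each unit ball meets the images of at most $R^{O(1)}$ edges. Hence there is a continuous function on $F'$ whose level sets each meet at most $R^{O(1)}r^\theta$ closed edges. Take a median of its values on the vertices, and delete the endpoints of the edges meeting that level. The remaining components have at most $r/2$ vertices.

We have deleted $O(r/R)+R^{O(1)}r^\theta$ vertices. Taking $R=2r^\varepsilon$ with $\varepsilon$ small shows that the separation profile of $\Gamma$ is $O(r^{1-\varepsilon})$. Repeated bisection gives the same bound for its cutwidth profile (\cite{HHKL}, \cite[Lemma 4.5]{Hume}). Finally, $\TO^1_K$ is bounded by this cutwidth profile, up to $\lesssim$, by \cite[Theorem 1.4 and Proposition 3.9]{Hume}.
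\end{proof}

\subsection{Thinness above $\tau$}

\begin{proposition}\label{prop:thin}
A triangulable group $S$ is $(\tau(S)+1)$-thin.
\end{proposition}

\begin{proof}
Let $V$ be the quotient of $\fs$ by the common kernel of the weights. If $S$ is balanced, let $\pi$ be the natural homomorphism $S\to V$. Otherwise there is a non-zero $v\in V$ on which all weights are non-negative, and we let $\pi$ be the homomorphism $S\to V/\R v$. In both cases $\pi$ maps onto $\R^k$ with $k=\tau(S)$. Its kernel $K$ is connected and satisfies the hypothesis of Lemma \ref{lem:fibre}.

Let $\sigma$ be a continuous section of $\pi$, and let $Z$ be compact with $\Cov(Z)\leq r$. In the notation of Lemma \ref{lem:glue}, map $Z_m$ to $K$ by
\[
g\longmapsto\sigma(m)^{-1}\,g\,\sigma(\pi(g)-m)^{-1}.
\]
This continuous map is at uniformly bounded distance in $S$ from a left translation. It is therefore regular, with constants independent of $m$ and $Z$. So $\TO^1(Z_m)\leq D\,\TO^1_K(Dr)$ for a constant $D$. Lemma \ref{lem:glue} gives $\TO^{k+1}_S\lesssim\TO^1_K$.
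\end{proof}

\section{A criterion for thickness}\label{sec:criterion}

This section builds the complexes which will be mapped into products of trees and into Lie groups, and shows that they force large overlap. Obtaining overlap from well-spread random fillings is an idea of Gromov \cite{Gromov}. All chains have coefficients in $\F_2$.

\subsection{Labelled polytopes}

\begin{definition}\label{defn:block}
Let $A$ be a real vector space of dimension $q\geq1$. A \textbf{block system} on $A$ consists of
\begin{itemize}
\item non-zero forms $\alpha_1,\ldots,\alpha_n$ spanning $A^*$;
\item numbers $p_i>0$ with $\sum_ip_i\alpha_i=0$;
\item a partition of $\{1,\ldots,n\}$ into blocks of size one or two.
\end{itemize}
For each block $b=\{i,j\}$ of size two we require $p_i=p_j$. We also require a vector $v_b\in A$ with $\alpha_i(v_b)=1$, $\alpha_j(v_b)=-1$ and $\alpha_l(v_b)=0$ for $l\notin b$.
\end{definition}

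Fix a block system and an integer $L\geq1$, and let $b(i)$ be the block containing $i$. Consider pairs $(a,c)$, where $a\in A$ and $c=(c_b)$ has one real coordinate for each block. Put $u_i=\alpha_i(a)+c_{b(i)}$, so that $\sum_ip_iu_i=\sum_ip_ic_{b(i)}$. Define the compact convex polytope
\[
B=\Big\{(a,c): \text{all } c_b\geq0,\ \text{all } u_i\geq0,\ \sum_ip_ic_{b(i)}\leq L\Big\}.
\]
Let $B^+$ be its face on which
\begin{equation}\label{eq:top}
\sum_ip_iu_i=\sum_ip_ic_{b(i)}=L.
\end{equation}
In the applications each value of $c$ describes one shape of box, and \eqref{eq:top} says that the boxes have equal volume.

Let $\Omega$ be a finite non-empty set. A \textbf{label} is a pair $(\omega,k)\in\Omega\times\Z$. It is \textbf{admissible} for $i$ at $(a,c)$ if $k\leq c_{b(i)}\leq k+1$. Let $W(\Omega)$ be the space of points of $B$ together with an admissible label for each $i$, where the $i$th label is forgotten whenever $u_i=0$. Let $W^+(\Omega)$ be the part over $B^+$. Maps of finite sets induce continuous maps of these spaces.

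The hyperplanes $c_b\in\Z$ cut $B$ into a polyhedral complex. Then $W(\Omega)$ is a finite regular cell complex. Over an open cell $\kappa$ of $B$ it has one cell for each admissible labelling of those $i$ with $u_i>0$ on $\kappa$.

We do not claim that $W^+(\Omega)$ is $(q-1)$-connected. The next result is a sufficient substitute. Its proof begins with the kind of decomposition used for the homology of reflection complexes in \cite{Davis}. We write $\sigma^0$ for the vertex set of a simplex $\sigma$.

\begin{proposition}\label{prop:chain}
Let $\Sigma$ be a finite simplicial complex of dimension at most $q$. There is an augmentation-preserving chain map $\phi:C_*(\Sigma)\to C_*(W^+(\Sigma^0))$ such that $\phi(\sigma)$ is supported in $W^+(\sigma^0)$ for every simplex $\sigma$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a quotient complex.} Fix $\Omega$ and an open cell $\kappa$ of $B$. If $u_i>0$ on $\kappa$, let $V_i(\kappa)$ be the vector space whose basis is the set of labels admissible for $i$ there. If $u_i=0$ on $\kappa$, let $V_i(\kappa)=\F_2$. The sum of coefficients is a surjection $V_i(\kappa)\to\F_2$; call its kernel $\tilde V_i(\kappa)$. We have
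\[
C_k(W(\Omega))=\bigoplus_{\dim\kappa=k}\ \bigotimes_{i=1}^nV_i(\kappa).
\]
The boundary is built from maps $V_i(\kappa)\to V_i(\kappa')$ which preserve sums of coefficients. So the subspaces $\tilde V_i$ induce a filtration of this chain complex, with graded pieces
\[
C^I=\bigoplus_\kappa\bigotimes_{i\in I}\tilde V_i(\kappa),\qquad I\subseteq\{1,\ldots,n\}.
\]
The piece $C^{\{1,\ldots,n\}}$ is a subcomplex. Let $\bar C(\Omega)$ be the quotient by it, and let $\bar C^+(\Omega)$ be the part of the quotient over $B^+$.

A cell contributing to $C^{\{1,\ldots,n\}}$ has all $u_i>0$. Within such a cell $a$ can be perturbed freely, so the cell has dimension at least $q$. Therefore
\begin{equation}\label{eq:low}
\bar C_k(\Omega)=C_k(W(\Omega))\quad\text{for } k<q.
\end{equation}

\textbf{Step 2: $\bar C(\Omega)/\bar C^+(\Omega)$ has zero homology.} It is enough to prove this for each $C^I$ with $I\neq\{1,\ldots,n\}$, taken relative to its part over $B^+$.

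Let $J$ be the set of blocks meeting $I$. Each $\kappa$ projects into one open cell $Q$ of the unit cubulation of $\R^J$. Filter by $\dim Q$. The graded pieces are direct sums over $Q$. The summand for $Q$ is spanned by the cells in the locally closed set
\[
U=\{(a,c)\in B\setminus B^+ : (c_b)_{b\in J}\in Q,\ u_i>0\text{ for all } i\in I\},
\]
and its coefficient space is constant. So it suffices to show that $H_*(\bar U,\bar U\setminus U)=0$, or equivalently that $H^*_c(U)=0$.

Choose $j\notin I$ and let $b=b(j)$. There are two cases.
\begin{itemize}
\item If $b\notin J$, vary $c_b$ alone. It is bounded below by the closed conditions $c_b\geq0$ and $u_l\geq0$ for $l\in b$. It is bounded above by the open condition $\sum_lp_lc_{b(l)}<L$.
\item If $b=\{i,j\}$ with $i\in I$, vary $a$ in the direction $v_b$. The only conditions affected are $u_i>0$ and $u_j\geq0$, and $u_i+u_j$ stays constant.
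\end{itemize}
In either case there is a linear projection whose non-empty fibres on $U$ are half-open intervals. These have zero compactly supported cohomology. The Leray spectral sequence with compact supports gives $H^*_c(U)=0$.

\textbf{Step 3: the chain map.} There is a single vertex of $W(\Omega)$ over $(0,0)$. Let $o$ be the chain map which sends every vertex of $\Sigma$ to it and vanishes in positive degrees. By induction on $\dim\sigma$ we find $\phi(\sigma)\in\bar C^+(\sigma^0)$ and $\chi(\sigma)\in\bar C(\sigma^0)$ with
\[
\partial\chi(\sigma)+\chi(\partial\sigma)=\phi(\sigma)+o(\sigma).
\]
By the inductive hypothesis, the chain $\chi(\partial\sigma)+o(\sigma)$ has boundary $\phi(\partial\sigma)$, which lies in $\bar C^+(\sigma^0)$. By Step 2 this chain can be written as $\partial\chi(\sigma)+\phi(\sigma)$, as required.

The identity shows that $\phi$ is a chain map preserving augmentation. For each $q$-simplex $\sigma$, lift $\phi(\sigma)$ arbitrarily to $C_q(W^+(\sigma^0))$. By \eqref{eq:low} this does not change its boundary, and no lift is needed in lower degrees.
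\end{proof}

\subsection{From chain maps to overlap}

\begin{proposition}\label{prop:criterion}
There is a constant $\varepsilon_q>0$ with the following property. Let $\cP$ be a finite set and let $\Psi:W^+(\cP)\to X$ be continuous, with image $Z$. Choose $\omega_0,\ldots,\omega_q\in\cP$ independently and uniformly. Suppose each ball of radius $2$ meets $\Psi(W^+(\{\omega_0,\ldots,\omega_q\}))$ with probability at most $\delta$. Then $\TO^q(Z)\geq\varepsilon_q/\delta$.
\end{proposition}

\begin{proof}
Let $f:Z\to\R^q$ have fibres covered by $t$ unit balls. Take a standard triangulation $\Sigma$ of a fine grid in a cube containing $f(Z)$. Each $q$-simplex meets at most $\Delta=\Delta(q)$ others. By Lemma \ref{lem:compact} we may assume that its preimage is covered by $t$ balls of radius $2$.

A uniformly random map $\Sigma^0\to\cP$ induces a random continuous map
\[
g:W^+(\Sigma^0)\longrightarrow W^+(\cP)\xrightarrow{\ f\circ\Psi\ }\Sigma.
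\]
For a $q$-simplex $\sigma$, the event that $g(W^+(\sigma^0))$ meets $\sigma$ has probability at most $t\delta$. It depends only on the values chosen at the vertices of $\sigma$. Suppose that $e(\Delta+1)t\delta\leq1$. By the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, there is an outcome in which none of these events occurs. Fix it.

For any simplex $\sigma$, the set $g(W^+(\sigma^0))$ misses every $q$-simplex containing $\sigma$. So it lies in the subcomplex formed by the simplices not containing $\sigma$. The same is true of a simplicial approximation to $g$, defined on a subdivision. Compose the resulting chain map with the map $\phi$ of Proposition \ref{prop:chain}. We get a chain endomorphism of $C_*(\Sigma)$ whose diagonal entries are all zero.

This endomorphism preserves augmentation and $\Sigma$ is contractible, so its Lefschetz number is $1\in\F_2$. That contradicts the Hopf trace formula. Hence $t\delta>1/(e(\Delta+1))$.
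\end{proof}

\section{Lower bounds}\label{sec:lower}

We now verify the criterion, first for trees and then for Lie groups. Throughout, $L$ is a large integer and implied constants do not depend on it.

\subsection{Products of trees}\label{sec:trees}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Use blocks of size one, and scale so that all $p_i\leq1$. Fix a vertical line $\gamma$ in $T$. Mark the two upward edges at each vertex by $0$ and $1$, so that $\gamma$ uses only the mark $0$. Let $F_i(k)$ be the finite set of vertical lines which
\begin{itemize}
\item agree with $\gamma$ up to height $-k$, and
\item leave a vertex of height $s$ by the mark $1$ only if $s<L/p_i$ and $\lfloor p_i(s+1)\rfloor>\lfloor p_is\rfloor$.
\end{itemize}
At a height $y\in[-k-1,L/p_i]$, these lines are evenly distributed over $2^{p_i(y+k)+O(1)}$ points.

Let $\cP$ be the set of arrays $\omega$ with an entry $\omega(i,k)\in F_i(k)$ for each $i$ and each integer $-1\leq k\leq L/p_i$. Given a point of $W^+(\cP)$ over $(a,c)$ with labels $(\omega^i,k_i)$, let $x_i$ be the point of $\omega^i(i,k_i)$ at height $\alpha_i(a)$. Let $\Psi$ send it to $(a,x_1,\ldots,x_n)$. If $u_i=0$, then $\alpha_i(a)\leq-k_i$, so $x_i\in\gamma$ whatever the label. Thus $\Psi$ is well-defined and continuous.

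Fix $(a,c)\in B^+$ and admissible $k_1,\ldots,k_n$. Then $\alpha_i(a)+k_i=u_i+O(1)$. By \eqref{eq:top}, independent random lines give a point which is uniformly distributed on a set of size $2^{L+O(1)}$. A ball of bounded radius contains $O(1)$ points of this set.

For fixed labels, $\Psi$ is uniformly Lipschitz. So, up to bounded error, we need consider only $L^{O(1)}$ choices of $(a,c,k_1,\ldots,k_n)$. Hence $\Cov(Z)\leq L^{O(1)}2^L$. There are only $(q+1)^n$ ways to draw the labels from $\omega_0,\ldots,\omega_q$, so Proposition \ref{prop:criterion} applies with $\delta=L^{O(1)}2^{-L}$. It gives $\TO^q(Z)\geq L^{-O(1)}2^L$ for every large $L$, which proves thickness.
\end{proof}

\subsection{Minimal subalgebras}

Let $S$ be triangulable with $q=\tau(S)\geq1$. There is a $q$-dimensional linear subspace $A\subseteq\fc$ such that the restrictions of the weights positively span $A^*$. If $S$ is balanced, take a complement to their common kernel. Otherwise, take the hyperplane in such a complement on which the sum of $\rho(S)$ independent weights vanishes. We do not assume that $A$ is a subalgebra.

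Call a non-zero $X\in\fs$ an \textbf{eigenvector} of weight $\alpha\in A^*$ if $[a,X]=\alpha(a)X$ for all $a\in A$. A non-zero bracket of eigenvectors is an eigenvector, and the weights add. So there are subalgebras of $[\fs,\fs]$ spanned by eigenvectors whose weights positively span $A^*$. Let $\fn$ be one of least dimension.

Choose eigenvectors $X_1,\ldots,X_n\in\fn$ projecting to a basis of $\fn/[\fn,\fn]$, with weights $\alpha_1,\ldots,\alpha_n$. They generate $\fn$, since $\fn$ is nilpotent. For $q=1$ the next lemma gives the Sol and split oscillator algebras of \cite[Proposition 1.10]{HMT}.

\begin{lemma}\label{lem:minimal}
The $\alpha_i$ belong to a block system in which $[X_i,X_j]\neq0$ exactly when $\{i,j\}$ is a block of size two. These brackets are central in $\fn$.
\end{lemma}

\begin{proof}
Every weight of $\fn$ is a sum of some of the $\alpha_i$, possibly with repetition. So the $\alpha_i$ positively span $A^*$. Fix $p_i>0$ with $\sum_ip_i\alpha_i=0$.

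Apply minimality to the ideal $\fn_i=[\fn,\fn]+\sum_{l\neq i}\R X_l$. This gives a non-zero $v_i\in A$ on which all weights of $\fn_i$ are non-positive. Necessarily $\alpha_i(v_i)>0$, and we scale so that $\alpha_i(v_i)=1$.

Suppose $[X_i,X_j]\neq0$. This bracket lies in $\fn_i$, so $\alpha_j(v_i)\leq-1$. Thus
\[
0=\sum_lp_l\alpha_l(v_i)\leq p_i-p_j.
\]
By symmetry $p_i=p_j$. Equality then forces $\alpha_j(v_i)=-1$ and $\alpha_l(v_i)=0$ for $l\neq i,j$. In particular $j$ is determined by $i$, and we obtain a block system.

The element $[X_i,[X_i,X_j]]$ lies in $\fn_i$, and its weight would be $1$ on $v_i$. So it vanishes, and by symmetry so does $[X_j,[X_i,X_j]]$. The other generators commute with both $X_i$ and $X_j$.
\end{proof}

Number the blocks $b=1,\ldots,m$, and let $N_b$ be the subgroup generated by the $\exp(\R X_i)$ with $i\in b$. Each $N_b$ is a line or a Heisenberg group, and different $N_b$ commute. Their centres need not be independent.

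\subsection{Sparse subsets of the blocks}

We need subsets of the $N_b$ whose growth rates are proportional to the $p_i$. They must also be almost closed under the Heisenberg multiplication, and different centres must not interfere. We obtain them by restricting digits in a large base.

Scale so that all $p_i\geq4$, and write $p_b$ for their common value on the block $b$. On $B$, the quantities $c_b$, $u_i$ and $|\alpha_i(a)|$ are at most $L/4$. Put
\[
R=L^{1+\max_i p_i},\qquad M=R^{m+1},\qquad D_b=\lfloor L^{p_b}/|b|\rfloor,\qquad e(a)=\exp(-(\ln M)a),
\]
where $|b|\in\{1,2\}$ is the size of the block. For an eigenvector $X$ of weight $\alpha$,
\begin{equation}\label{eq:conj}
e(a)^{-1}\exp(X)\,e(a)=\exp(M^{\alpha(a)}X).
\end{equation}

We use finite sums $x=\sum_sx_sM^s$ with integer \textbf{digits} $x_s$. We add and multiply them as Laurent polynomials, without carrying. All digits will be $O(R/L)$. So the leading non-zero term dominates the others, and the sum determines its digits.

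For $b=\{i\}$ write $\langle x\rangle=\exp(xX_i)$. Let $F_b(k)=F_b^+(k)$ be the set of $\langle x\rangle$ where $x$ has digits in $[0,D_b)$ in positions $-L,\ldots,k$.

For $b=\{i,j\}$ put $Y_b=[X_j,X_i]$, of weight $\gamma_b=\alpha_i+\alpha_j$. Write
\[
\langle x,y,z\rangle=\exp(xR^bX_i)\exp(yX_j)\exp(zR^bY_b),
\]
where the exponent $b$ is the number of the block. Then
\begin{equation}\label{eq:law}
\langle x,y,z\rangle\langle x',y',z'\rangle=\langle x+x',\ y+y',\ z+z'+x'y\rangle.
\end{equation}
Let $F_b(k)$ be the set of $\langle x,y,z\rangle$ such that
\begin{itemize}
\item $x$ and $y$ have digits in $\{0,1\}$ in positions $-L,\ldots,k$;
\item $z$ has digits in $[0,D_b)$ in positions $-2L,\ldots,2k$.
\end{itemize}
Define $F_b^+(k)$ in the same way, but with the digits of $z$ in $[-L^2,D_b+L^2)$. In all these sets, digits in other positions are zero.

The coordinates $x,y,z$ have weights $\alpha_i,\alpha_j,\gamma_b$ respectively. Say that $g\in N_b$ is \textbf{small at $a$} if each of its coordinates, of weight $\alpha$ say, has absolute value at most $L^{O(1)}M^{-\alpha(a)}$. In this case
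\begin{equation}\label{eq:small}
d(e(a),g\,e(a))=O(\ln L).
\end{equation}
To see this, use \eqref{eq:conj}, apply (E2) to the lines $\R X_i$, and write the central part as a commutator.

\begin{lemma}\label{lem:count}
Let $(a,c)\in B^+$, and let $k_b$ be integers with $|k_b-c_b|\leq2$. For $g=(g_b)\in\prod_bF_b^+(k_b)$, put $\bar g=g_1\cdots g_m\,e(a)$.
\begin{enumerate}
\item[(i)] The points $\bar g$ are covered by $L^{L+O(1)}$ unit balls.
\item[(ii)] For uniformly random $g$, a given unit ball contains $\bar g$ with probability at most $L^{-L+O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a coordinate of weight $\alpha$, call a position $s$ \textbf{visible} if $s\geq-\alpha(a)$. The coordinates $x,y,z$ have $u_i+O(1)$, $u_j+O(1)$ and $u_i+u_j+O(1)$ visible digits respectively. Write $u_b=\sum_{i\in b}u_i$. The number of possibilities for the visible digits of the block $b$ is
\[
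\big(L^{p_b}+O(L^2)\big)^{u_b+O(1)}=L^{p_bu_b+O(1)},
\]
because $p_b\geq4$ and $u_b\leq L$. This remains true if the range of the digits of $z$ is enlarged by a further $O(L^2)$. By \eqref{eq:top}, the product over all blocks is $L^{L+O(1)}$.

(i) Denote the visible and invisible parts of a sum by the superscripts $+$ and $-$. For a block of size one, $\langle x\rangle=\langle x^+\rangle\langle x^-\rangle$. For a block of size two, put $\zeta=z-x^-y$. Its digits differ from those of $z$ by $O(L)$. By \eqref{eq:law},
\[
\langle x,y,z\rangle=\langle x^+,y^+,\zeta^+\rangle\,\langle x^-,y^-,\zeta^-+x^-y^-\rangle.
\]
In both cases the second factor is small at $a$. There are $L^{L+O(1)}$ possibilities for the tuple of first factors. Since the blocks commute, (i) follows from \eqref{eq:small} and (E1).

(ii) Suppose $\bar g$ and $\bar g'$ lie in the given ball. Then $\bar g^{-1}\bar g'$ lies in a fixed compact subset of $\exp\fn$. The $X_i$ are independent modulo $[\fn,\fn]$. So by \eqref{eq:conj}, each coordinate $x$ or $y$, of weight $\alpha$, differs between $g$ and $g'$ by $O(M^{-\alpha(a)})$. Thus the ball determines all but at most one visible digit of each $x$ and each $y$.

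Now suppose that $g$ and $g'$ also have the same $x$ and $y$ in every block. Then $\sum_{|b|=2}(z'_b-z_b)R^bM^{\gamma_b(a)}Y_b$ is bounded. Separating the different weights, for each $\gamma$ we get
\[
\Big\|\sum_{b:\,\gamma_b=\gamma}\ \sum_s(z'_{b,s}-z_{b,s})R^{(m+1)s+b}\,Y_b\Big\|=O(M^{-\gamma(a)}).
\]
The exponents $(m+1)s+b$ are distinct integers, and the digits are $O(R/L)$. So the leading non-zero term dominates, whatever the linear relations among the $Y_b$. Hence $z_b$ and $z'_b$ agree in all but at most one visible position.

The digits of a uniformly random $g$ are independent and uniform. So (ii) follows from the count of visible digits, by conditioning on all the $x$ and $y$.
\end{proof}

\subsection{Paths in a Heisenberg block}

Let $b=\{i,j\}$. An \textbf{$i$-step} is right multiplication by some $\langle\xi,0,0\rangle$, and a \textbf{$j$-step} is right multiplication by some $\langle0,\xi,0\rangle$. The size of the step is $|\xi|$.

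\begin{lemma}\label{lem:route}
Let $-1\leq k,k'\leq L$ be integers with $|k-k'|\leq1$, and put $k^*=\max\{k,k'\}$. There is an $\ell\leq L^{O(1)}$ and, for each $(g,g')\in F_b(k)\times F_b(k')$, a sequence $g=g^0,\ldots,g^\ell=g'$ in $F_b^+(k^*)$ such that:
\begin{enumerate}
\item[(i)] consecutive terms differ by an $i$-step or a $j$-step of size at most $2M^{k^*}$;
\item[(ii)] if $g,g'$ are independent and uniform, then each $g^t$ takes any given value with probability at most $L^{O(1)}/|F_b^+(k^*)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=\langle x,y,z\rangle$ and $g'=\langle x',y',z'\rangle$. Put $w=(x'-x)y$, whose digits are $O(L)$. The first two steps lead to $\langle x',y,z+w\rangle$ and then to $\langle x',y',z+w\rangle$.

Next we change the digits of $z+w$ to those of $z'$, in increasing order of position $s\in[-2L,2k^*]$. For each $s$, fix $s_1,s_2\in[-L,k^*]$ with $s_1+s_2=s$. Choose $\xi=\pm M^{s_1}$ and $\eta=\pm M^{s_2}$ so that adding them flips a digit of $x'$ and of $y'$ respectively. By \eqref{eq:law}, the four alternating steps $\xi,\eta,-\xi,-\eta$ subtract $\xi\eta$ from the third coordinate. The steps $\eta,\xi,-\eta,-\xi$ add $\xi\eta$.

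So four steps change the digit in position $s$ by $1$ in either direction. During these steps the third coordinate differs from its starting value by one of
\begin{equation}\label{eq:errors}
0,\qquad \xi y',\qquad \xi(y'+\eta),\qquad \pm\xi\eta.
\end{equation}
All of these have digits in $\{-1,0,1\}$. At most $2D_b$ changes are needed in each position. Pad with trivial steps so that each position takes exactly $8D_b$ steps. The sequence stays in $F_b^+(k^*)$ and satisfies (i).

For (ii), fix $t>2$. This fixes the position $s$ being treated. The first two coordinates of $g^t$ agree with $x',y'$ except in one fixed position each. So they take given values with probability $O(4^{-L-k^*})$.

Now condition on $x,y,x',y'$. Up to one of the terms \eqref{eq:errors}, which are now known, the third coordinate has the digits of $z'$ below position $s$ and those of $z+w$ above it. These digits are independent, and all but at most two are uniform on $D_b$ values. Altogether, a given value of $g^t$ has probability at most
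\[
O\big(4^{-L-k^*}D_b^{-2L-2k^*+2}\big).
\]
This proves (ii), because $(1+2L^2/D_b)^{O(L)}=O(1)$. For $t\leq2$ the same estimate follows directly from the formulas for $g^t$.
\end{proof}

\subsection{Thickness up to $\tau$}

\begin{proposition}\label{prop:thick}
A triangulable group $S$ with $q=\tau(S)\geq1$ is $q$-thick.
\end{proposition}

\begin{proof}
Let $\cP$ be the set of arrays $\omega$ with entries $\omega(i,k)\in F_{b(i)}(k)$, for $1\leq i\leq n$ and $-1\leq k\leq L$. A label $(\omega,k)$ for the index $i$ \textbf{names} the element $\omega(i,k)$.

\textbf{Step 1: the map $\Psi:W^+(\cP)\to S$.} Take a labelled point over $(a,c)\in B^+$. For a block $b=\{i\}$ whose label names $\langle x\rangle$, put $h_b=\langle\min\{1,u_i\}\,x\rangle$.

For a block $b=\{i,j\}$, Lemma \ref{lem:route} gives a sequence from the element $g$ named by the $j$th label to the element $g'$ named by the $i$th label. Turn it into a continuous path
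\[
(\eta,\mu):[0,1]\to N_b\times[0,1]
\]
from $(g,0)$ to $(g',0)$, as follows. Each $i$-step is traversed along its one-parameter subgroup while $\mu=0$. Each $j$-step is traversed likewise while $\mu=1$. The coordinate $\mu$ changes only while $\eta$ rests at a term of the sequence.

If $u_b>0$, evaluate this path at $u_i/u_b$. Let $h_b$ be $\eta$ with its three coordinates multiplied by $\min\{1,u_b\}$, and put $u_i'=\mu u_b$. If $u_b=0$, put $h_b=1$ and $u_i'=0$. Finally, define
\[
a'=a+\sum_{b=\{i,j\}}(u_i'-u_i)v_b,\qquad \Psi=h_1\cdots h_m\,e(a').
\]
Passing from $a$ to $a'$ replaces $(u_i,u_j)$ by $(\mu u_b,(1-\mu)u_b)$ in each block of size two. So $(a',c)\in B^+$.

For fixed labels these formulas are continuous, including where $u_b=0$. If $u_b=0$, neither label of the block matters. If just one of $u_i,u_j$ vanishes, the path is evaluated at the endpoint named by the other label. So forgotten labels do not affect $\Psi$, and $\Psi$ is continuous on $W^+(\cP)$.

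\textbf{Step 2: discretising.} We claim that $h_b$ is an element $g_b$ multiplied on the right by an element small at $a'$. Here $g_b$ is the named element if $|b|=1$, and a term of the sequence if $|b|=2$. In either case $g_b\in F_b^+(k_b)$ for some $k_b$ with $k_b\leq c_b\leq k_b+1$.

If $u_b\leq1$, then $\alpha_l(a')\leq1-c_b$ for $l\in b$. So $h_b$ and all the candidates for $g_b$ are small at $a'$, and the claim follows from \eqref{eq:law}. If $u_b>1$, the only case to check is that a step is being traversed. During an $i$-step we have $\mu=0$, so $\alpha_i(a')=-c_b$. The step has size at most $2M^{c_b}$, so every part of it is small at $a'$. The same argument applies to $j$-steps.

By (E3), there is a set of $L^{O(1)}$ points $(a'',c'')\in B^+$ with the following property. Each $(a',c)\in B^+$ satisfies $d(e(a'),e(a''))\leq1$ and $\|c-c''\|_\infty\leq1$ for one of them. By \eqref{eq:small}, every value of $\Psi$ is then within $O(\ln L)$ of a point
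\begin{equation}\label{eq:model}
g_1\cdots g_m\,e(a''),\qquad g_b\in F_b^+(k_b),\quad |k_b-c''_b|\leq2.
\end{equation}
By Lemma \ref{lem:count}(i) and (E1), the image $Z$ of $\Psi$ has $\Cov(Z)\leq L^{L+O(1)}$.

\textbf{Step 3: completing the proof.} Choose $\omega_0,\ldots,\omega_q\in\cP$ at random. The points \eqref{eq:model} arising from $W^+(\{\omega_0,\ldots,\omega_q\})$ are indexed by the following data:
\begin{itemize}
\item the point $(a'',c'')$;
\item an index in $\{0,\ldots,q\}$ and an integer $k$ for each of the $n$ labels;
\item a place in the sequence for each block of size two.
\end{itemize}
There are $L^{O(1)}$ choices. For a fixed choice, the $n$ named elements are independent and uniform, since they are entries with different first indices. By Lemma \ref{lem:route}(ii), the law of $(g_b)$ is at most $L^{O(1)}$ times the uniform law on $\prod_bF_b^+(k_b)$.

By Lemma \ref{lem:count}(ii), (E1) and a union bound, Proposition \ref{prop:criterion} applies with $\delta=L^{-L+O(1)}$. So there is a constant $D>0$ such that
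\[
\TO^q_S(L^{L+D})\geq L^{L-D}
\]
for all large $L$. Given large $r$, take the greatest $L$ with $L^{L+D}\leq r$. Then $r\leq L^{L+D+2}$ and $L\leq\ln r$. Hence $\TO^q_S(r)\geq r/(\ln r)^{2D+2}$.
\end{proof}

\section{The dichotomy and its consequences}\label{sec:applications}

\subsection{Obstructing regular maps}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:obstruct}]
For triangulable groups, Theorem \ref{thm:main} follows from Propositions \ref{prop:thin} and \ref{prop:thick} and monotonicity in $q$. No space is both $q$-thick and $q$-thin. So by Lemma \ref{lem:mono}, $\tau$ is monotone under regular maps of triangulable groups.

Let $\Aff=\R\rtimes\R$ be the connected affine group of the line. The group $S\times\Aff$ has rank $\rho(S)+1$ and is never balanced. Therefore
\[
\rho(S)=\tau(S\times\Aff).
\]
A regular map $S\to S'$ induces a regular map $S\times\Aff\to S'\times\Aff$, so $\rho$ is monotone too. In particular $\rho(G)$ and $\tau(G)$ do not depend on the triangulable model of $G$. By Lemma \ref{lem:mono}, $G$ has the same profiles as its model. This proves Theorem \ref{thm:main} and Theorem \ref{thm:obstruct}(i).

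For Theorem \ref{thm:obstruct}(ii), let $A$ be the product of the hyperplanes of sum zero in $\R^{d_1+1},\ldots,\R^{d_k+1}$. Let the $\alpha_i$ be the coordinate functions, which positively span $A^*$. The points of $T(\alpha)$ with integer heights are coarsely dense, and they are the vertices of $\prod_jH^{d_j+1}$.

On this vertex set, the graph metric and the metric of $T(\alpha)$ are both proper and invariant under a common transitive group. So they are coarsely equivalent, and we obtain a regular map $T(\alpha)\to G$. By Theorem \ref{thm:trees} and Lemma \ref{lem:mono}, $G$ is $(\sum_jd_j)$-thick. Hence $\sum_jd_j\leq\tau(G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
Ranks add under direct products, and a product is balanced exactly when both factors are. Therefore
\[
\tau(G)+\tau(G')\leq\tau(G\times G')\leq\tau(G)+\tau(G')+1.
\]
Both statements now follow from Theorem \ref{thm:main}.
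\end{proof}

\subsection{Sharp logarithms}

\begin{proof}[Proof of Proposition \ref{prop:logs}]
Connected Lie groups have finite Assouad--Nagata dimension \cite{HP}. So $\TO^1_G(r)\lesssim r/\ln(1+r)$ by \cite[Corollary 1.16]{Hume}. Take an optimal map $\pi:Z\to\R^k$ on a compact set, and rescale it so that Lemma \ref{lem:compact} applies to cubes of side $2$. Lemma \ref{lem:glue} gives
\[
\TO^{k+1}_G(r)\leq3^k\,\TO^1_G\big(D\,\TO^k_G(r)\big)
\]
for a constant $D$. The upper bound follows by induction.

Now let $S=N\rtimes\R^d$ have rank $\rho>q$. Choose a $\rho$-dimensional subspace $A\subseteq\R^d$ such that the weights span $A^*$. Define $\fn$ as before Lemma \ref{lem:minimal}, with ``span'' in place of ``positively span''. If $[X_i,X_j]\neq0$, then the weights of $\fn_i$ would still span. So $\fn$ is abelian, and by minimality it has dimension $\rho$. Thus $\fn+A$ is the Lie algebra of a subgroup $\Aff^\rho$. This subgroup is quasi-isometric to $(\HH^2)^\rho$, so $T^{q+1}$ maps regularly to $S$.

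It remains to see that $\TO^q_{T^{q+1}}(r)\gtrsim r/\ln(1+r)^q$. This bound is due to Hume \cite[\S6.2]{Hume}, and it can also be seen as follows. The join of $q+1$ copies of $\Omega$ is $(q-1)$-connected. So Proposition \ref{prop:chain}, and hence Proposition \ref{prop:criterion}, holds with this join in place of $W^+(\Omega)$.

Let $\cP$ be the set of $(q+1)$-tuples of upward paths of length $L$ from a fixed vertex of height $0$. Send the point $\sum_it_i\omega^i$ of the join to the tuple whose $i$th entry is at height $Lt_i$ on the $i$th path of $\omega^i$. The heights add up to $L$. So the image is covered by $O(L^q2^L)$ unit balls, and we may take $\delta=O(2^{-L})$. This gives the required bound.
\end{proof}

\end{document}
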